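\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em}

\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bG}{\mathbb G}
\newcommand{\bK}{\mathbb K}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\kb}{\mathfrak b}
\newcommand{\ko}{\mathfrak o}
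\newcommand{\kp}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ol}{\overline}

\title[Big local systems and Lang's conjecture]{Hyperbolicity of quasi-projective varieties with a big local system: a second main theorem for discs and Lang's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex quasi-projective variety of log general type whose fundamental group has a big linear representation. The coefficient field is arbitrary, and the representation need not be reductive. We prove a second main theorem, truncated at level one, for all holomorphic discs in a compactification of $X$. Its error term is linear in the proximity of the centre of the disc to a fixed divisor. We deduce Lang's conjecture for varieties with a big local system: such a variety is of log general type if and only if it is Kobayashi hyperbolic modulo a proper Zariski closed subset. The earlier theorems of Cadorel, Deng and Yamanoi concern entire curves and punctured discs, and require reductivity in characteristic zero.
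\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hyperbolicity and fundamental groups}
Lang \cite{Lan86} conjectured that a projective variety $X$ is of general type exactly when it is \emph{pseudo Kobayashi hyperbolic}. This means that, for some Zariski closed $Z\subsetneq X$, the Kobayashi pseudodistance $d_X(x,x')$ is positive whenever $x\notin Z$ and $x'\ne x$. The same is expected for quasi-projective varieties of log general type. A pseudo Kobayashi hyperbolic variety is \emph{pseudo Brody hyperbolic}: its non-constant entire curves lie in $Z$. The converse is not formal, because Brody's lemma does not control the position of the curve it produces.

A representation $\varrho:\pi_1(X)\to\GL_N(\bK)$ is \emph{big} if $\varrho(\pi_1(V^{\rm norm}))$ is infinite for all positive-dimensional closed subvarieties $V$ not contained in a fixed countable union of proper subvarieties. Extending \cite{Yam10,CCE15}, Cadorel, Deng and Yamanoi \cite[Theorem A]{CDY25b} treated big Zariski dense representations into complex semisimple groups. They showed that $X$ is then of log general type, and that entire curves and punctured discs with an essential singularity lie in a proper closed subset. For big reductive representations they proved that these properties are equivalent \cite[Theorem C]{CDY25b}. Deng and Yamanoi \cite{DY25} obtained the analogues in positive characteristic. Brunebarbe \cite{Bru22} studied entire curves in projective varieties with a large local system. Pseudo Kobayashi hyperbolicity was proved by Yamanoi for closed subvarieties of log general type in abelian and semi-abelian varieties \cite{Yam19,Yam23}.

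We remove the hypotheses on the monodromy group and on the field, and we prove an inequality that is uniform over all discs. Let $X$ be Zariski open in a projective variety $\ol X$, with Fubini--Study form $\omega$. For a hypersurface section $Z=\{s=0\}\subsetneq\ol X$ put $\lambda_Z=-\log\|s\|$, with $s$ scaled so that $\lambda_Z\ge1$. For a holomorphic map $f:\bD\to\ol X$ from the unit disc put
\[
T_f(r)=\int\log^+\frac r{|z|}\,f^*\omega,\qquad
N_f(r)=\sum_{f(z)\notin X}\log^+\frac r{|z|}.
\]
The sum is taken without multiplicities.

\begin{thmx}\label{thmA}
Let $X$ be a normal quasi-projective variety of log general type. Suppose that there is a big representation $\varrho:\pi_1(X)\to\GL_N(\bK)$, where $\bK$ is any field. Then there are a hypersurface section $Z\subsetneq\ol X$ and a constant $C$ such that
\[
T_f(r)\le C\Bigl(N_f(R)+\log\frac1{R-r}+\lambda_Z(f(0))\Bigr)
\]
for every holomorphic map $f:\bD\to\ol X$ and all $\frac12\le r<R<1$. In particular, after increasing $C$:
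\begin{enumerate}
\item every holomorphic map $f:\bD\to X$ satisfies
\[
T_f(r)\le C\Bigl(\log\frac1{1-r}+\lambda_Z(f(0))\Bigr),\qquad |f'(0)|_\omega\le e^{C\lambda_Z(f(0))};
\]
\item $X$ is Kobayashi hyperbolic modulo $Z$;
\item every $f:\bC\to\ol X$ satisfies $T_f(r)\le C\bigl(N_f(2r)+\lambda_Z(f(0))\bigr)$ for all $r>0$.
\end{enumerate}
\end{thmx}

The two error terms have the best possible order (Remark \ref{rem:sharp}). The constant is not effective, and we do not obtain the sharp coefficient predicted by Vojta. In the setting of \cite[Theorem A]{CDY25b} the hypothesis of log general type is automatic.

\begin{corx}\label{corB}
Let $X$ be a normal quasi-projective variety with a big Zariski dense representation into a semisimple group over an algebraically closed field $\bK$. Then all conclusions of Theorem \ref{thmA} hold for $X$. If $\bK=\bC$, they hold for every conjugate $X^\sigma$, $\sigma\in\operatorname{Aut}(\bC/\bQ)$.
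\end{corx}

\subsection{On Lang's conjecture}
Theorem \ref{thmA} has a converse, which gives the conjecture for all big local systems.

\begin{thmx}\label{thmC}
Let $X$ be a normal quasi-projective variety with a big representation $\pi_1(X)\to\GL_N(\bK)$, where $\bK$ is any field. The following are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X$ is of log general type;
\item the inequality of Theorem \ref{thmA} holds for some $Z$ and $C$;
\item $X$ is pseudo Kobayashi hyperbolic;
\item $X$ is pseudo Brody hyperbolic.
\end{enumerate}
\end{thmx}

\subsection{A result on solvable monodromy}
Most of the paper is devoted to a relative statement. In it, $T(r,g)$ denotes the Nevanlinna characteristic of a meromorphic function.

\begin{thmx}[see Theorem \ref{thm:solvable}]\label{thmD}
Let $U\subset\ol U$ be a smooth quasi-projective variety of log general type, $\varrho:\pi_1(U)\to\GL_N(\bC)$ a big representation, and $q=(q_i)$ a morphism from $U$ to an affine space. Suppose that $\varrho(\pi_1(V))$ is virtually solvable for every morphism $V\to U$ from a smooth variety on which $q$ is constant. Then the inequality of Theorem \ref{thmA} holds for $U$, with $C\sum_iT(R,q_i\circ f)$ added on the right.
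\end{thmx}

Proofs for an entire curve use the differential equations that it satisfies. A sequence of discs satisfies such equations only approximately, and only on part of each disc. We choose the centres so that the ideal of approximate equations is minimal. This forces the equations to persist on domains carrying a positive proportion of the characteristic function. The boundary points of these domains define valuations of a differential field, and these valuations satisfy a Liouville theorem. The rest of the proof takes place in that field.

\subsection{Structure of the paper and relation to earlier methods}
Sections \ref{sec:pre} and \ref{sec:area} are preparatory. We construct the valuations in \S\ref{sec:val} and complete the proof of Theorem \ref{thmD} in \S\ref{sec:alg}. Theorem \ref{thmA} is proved in \S\ref{sec:A} and Theorem \ref{thmC} in \S\ref{sec:C}.

Several ingredients are borrowed. The use of auxiliary sections to count tangencies with a branch divisor comes from \cite{Yam04,NWY08}. The section vanishing along a leaf in Lemma \ref{lem:leaf} is modelled on \cite{Yam10,CDY25a}. In \S\ref{sec:alg} we use Kolchin's translation argument \cite{Kol73}, Buium's derivations on vector extensions \cite{Bui92}, and the jet argument of Pillay and Ziegler \cite{PZ03}. Lemma \ref{lem:finite} is a counterpart of the nilpotency theorems for special varieties in \cite{CDY25c,CDHP26}. The growth of Seshadri constants in \'etale covers, used in \S\ref{sec:area}, appears in \cite{DD19}.

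\subsection*{Convention and notation}
We normalize $dd^c\log|z|=\delta_0$ and $\omega=dd^c\log\|x\|$. The letter $C$ denotes a constant and $Z$ a hypersurface section. Both may increase from line to line, and neither depends on the disc. Along a map $f$ we often write $\lambda_Z$ for $\lambda_Z\circ f$. A singular variety is of log general type if a desingularization is.

\section{Preliminaries and notation}\label{sec:pre}

\subsection{Multidiscs}
A \emph{multidisc} of degree $d$ is a holomorphic map $f:Y\to\ol X$, where $Y$ is a connected Riemann surface with a proper holomorphic map $z:Y\to\bD$ of degree $d$. Derivatives and the area element $dA$ refer to $z$. Let $\cB_f\subset\bD$ be the set of points over which $z$ ramifies or $f$ leaves $X$. We may always assume that $0\notin\cB_f$. Define $T_f$ as before, and put
\begin{gather*}
N_f(r)=\sum_{b\in\cB_f}\log^+\frac r{|b|},\qquad
\lambda_Z(f)=\sum_{z(y)=0}\lambda_Z(f(y)),\\
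S_f(r,R)=N_f(R)+\log\frac1{R-r}+\lambda_Z(f).
\end{gather*}
For $g$ meromorphic on $Y$, the characteristic $T(r,g)$ is summed over the sheets. Throughout, $\frac12\le r<R<1$, and $C$ and $Z$ may depend on $d$.

\begin{dfn}
We say that $X$ \emph{satisfies} (SMT) if for each $d$ there are $C$ and $Z$ such that $T_f(r)\le CS_f(r,R)$ for all multidiscs of degree $d$ and all $r,R$.
\end{dfn}

For a rational map $\varphi$ from $\ol X$ to a projective variety, the first main theorem gives
\begin{equation}\label{eq:fmt}
T_{\varphi\circ f}(r)\le C\bigl(T_f(r)+\lambda_Z(f)\bigr).
\end{equation}
If $\varphi$ is generically finite onto its image, the two characteristics may be exchanged. The same bound holds for $T(r,g\circ f)$ if $g$ is an algebraic function on $X$ that is single-valued along $f$. Hence (SMT) does not depend on $\ol X$. It descends from a finite \'etale cover and from a proper modification, since multidiscs lift without changing $\cB_f$.

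\begin{lem}\label{lem:absorb}
To prove {\rm(SMT)}, it suffices to prove $T_f(r)\le\theta T_f(R)+CS_f(r,R)$ with a fixed $\theta<1$. The same holds if a non-negative non-decreasing function of $R$ is added to $S_f$.
\end{lem}
\begin{proof}
Iterate along $r_i=R-2^{-i}(R-r)$, using $S_f(r_i,r_{i+1})\le S_f(r,R)+(i+1)\log2$.
\end{proof}

We use the lemma on the logarithmic derivative in the following form.

\begin{lem}\label{lem:ldl}
\begin{enumerate}
\item A meromorphic function $g$ on $Y$ without zeros or poles over $0$ satisfies
\[
\int_{|z|<r}|g'/g|^{2/3}\,dA\le C\,\frac{1+T(R,g)+T(R,1/g)}{R-r}.
\]
\item Let $\ol X$ be smooth with simple normal crossing boundary, and let $|\cdot|_{\log}$ be a smooth metric on its logarithmic tangent bundle. For $r'\in(r,R)$ let $\sigma$ be the sum of the Green potential of $\cB_f$ in $\{|z|<r'\}$ and the Poisson integral of $\log(1+\max|f'|_{\log})$, the maximum being over the sheets. Given $\varepsilon>0$, one can choose $r'$, with $\cB_f\cap\{|z|=r'\}=\emptyset$, so that
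\[
\sigma(0)\le\varepsilon T_f(R)+C_\varepsilon S_f(r,R).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Put $u=\log|g|$ and $T=T(R,g)+T(R,1/g)$. By Cartan's identity, the number of solutions of $g=e^{t+i\vartheta}$ in $|z|<r$, averaged over $\vartheta$, is at most $CT/(R-r)$ for each $t$. So $\int|\nabla u|^2(1+u^2)^{-1}dA\le CT/(R-r)$. Also $\int|u|\,dA\le CT$. Now (i) follows from $|\nabla u|^{2/3}\le|\nabla u|^2(1+u^2)^{-1}+1+|u|$.

For (ii), note that $|f'|_{\log}\le C\sum_i|(g_i\circ f)'/(g_i\circ f)|$ for finitely many rational functions $g_i$. Apply (i) and \eqref{eq:fmt} at the radius $(r+R)/2$, choose $r'$ by Fubini's theorem, and use the concavity of the logarithm.
\end{proof}

Near $b\in\cB_f$ one has $|f'|_{\log}=O(|z-b|^{-1})$. Thus $\log(1+|f'|_{\log})-\sigma$ is bounded above there.

\subsection{Unipotent bundles}\label{sec:unip}
Let $E$ be an iterated extension of trivial bundles. In a smooth splitting, $\bar\partial_E=\bar\partial+\beta$ with $\beta$ strictly triangular. Rescaling the graded pieces by successive powers of $\varepsilon\in(0,1]$ multiplies each block of $\beta$ by a positive power of $\varepsilon$. This gives metrics with
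\[
\varepsilon^{\operatorname{rk}E}|\cdot|_1\le|\cdot|_\varepsilon\le|\cdot|_1,
\]
whose curvature is bounded by $\varepsilon$ times a fixed continuous function. For an algebraic bundle on a quasi-projective manifold, the splitting and this function can be taken semi-algebraic.

\subsection{Results from non-abelian Hodge theory}
Let $X=\ol X\setminus D$, with $\ol X$ smooth and $D$ a simple normal crossing divisor. A \emph{spectral cover} is a finite cover $\pi:\ol\Sigma\to\ol X$, with $\ol\Sigma$ normal, that is \'etale outside the zero sets of finitely many non-zero sections $\tau_i$ of $\pi^*\Omega_{\ol X}(\log D)$. We call it \emph{full} if $\Sigma=\pi^{-1}(X)$ has a morphism to a semi-abelian variety that is generically finite onto its image.

\begin{thm}[\cite{CDY25b}]\label{thm:CDY}
Let $X$ be a smooth quasi-projective variety.
\begin{enumerate}
\item A reductive representation of $\pi_1(X)$ over a non-archimedean local field gives a spectral cover $\Sigma$ and a morphism from $\Sigma$ to a semi-abelian variety. If this morphism contracts a subvariety, then the representation is bounded on the image of that subvariety in $X$.
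\item After a finite \'etale cover and a proper modification, any complex linear representation of $\pi_1(X)$ is the pull-back of a big representation under a dominant morphism to a smooth quasi-projective variety.
\item Suppose that $\pi_1(X)$ has a big Zariski dense representation into an almost simple complex group. Then $X$ is of log general type. Moreover, $X$ has a full spectral cover, or it carries a polarized integral variation of Hodge structures whose period map is generically finite onto its image.
\end{enumerate}
\end{thm}
Part (i) is Theorem E of \cite{CDY25b} together with its construction. Part (ii) is the factorisation result used there for Corollary B. Part (iii) is Theorem A there, with the alternative established in Step 1 of its proof and the description of the spectral cover in the proof of Theorem F.

\section{Discs of bounded area}\label{sec:area}

In \S\S\ref{sec:area}--\ref{sec:alg}, the data $U,\varrho,q$ are as in Theorem \ref{thmD}, and $\ol U$ is smooth. The next lemma uses only the bigness of $\varrho$.

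\begin{lem}\label{lem:area}
For each $a\ge1$ there are $C$ and $Z$ such that every holomorphic $f:\bD\to U$ with $\int f^*\omega\le a$ satisfies $|f'(0)|_\omega\le e^{C\lambda_Z(f(0))}$.
\end{lem}
\begin{proof}
We may assume that $f$ is holomorphic near $\ol\bD$.

\smallskip\noindent\emph{Step 1. For a suitable $Z$, every disc in $U$ satisfies}
\begin{equation}\label{eq:sesh}
\log|f'(0)|_\omega\le T_f(1)/2a+\lambda_Z(f(0)).
\end{equation}
Put $n=\dim U$ and $b=(3an)^n$. Subvarieties of degree less than $b$ form a bounded family. By generic topological triviality, the fundamental groups of their normalizations give finitely many conjugacy classes of subgroups of $\pi_1(U)$. The group $\varrho(\pi_1(U))$ is residually finite. So it has a finite quotient in which each of these subgroups with infinite $\varrho$-image has order at least $b$.

Let $\ol U'\to\ol U$ be the corresponding normal cover, and $L$ the pull-back of $\cO(1)$. Every positive-dimensional subvariety of $\ol U'$ through a very general point has $L$-degree at least $b$. By \cite[Theorem 3.1]{EKL95}, if such subvarieties of each dimension $i$ have degree at least $(i\alpha)^i$, then the Seshadri constant at a very general point is at least $\alpha$. Here $\alpha=3a$. Hence some $L^\ell$ generates $m$-jets on a dense open set, with $m\ge2a\ell$ \cite[Theorem 5.1.17]{Laz04}.

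Shrink this set so that it is affine, has \'etale coordinates $x_i$, and trivializes $L$. The jet map then splits algebraically. Lift $f$ to $\ol U'$. There is a section $s$ of $L^\ell$, of norm at most $e^{C\lambda_Z(f(0))}$, whose $m$-jet at $f(0)$ is $(x_i-x_i(f(0)))^m$. Jensen's formula for $(s\circ f)/z^m$ gives
\[
m\log|(x_i\circ f)'(0)|\le\ell T_f(1)+C\lambda_Z(f(0)).
\]
Replacing $Z$ by a multiple gives \eqref{eq:sesh}.

\smallskip\noindent\emph{Step 2. Reparametrization.}
Let $z_1$ maximize $(1-|z|)|f'|_\omega e^{-3\lambda_Z}$. It suffices to bound this maximum. Restrict $f$ to the disc with centre $z_1$ and radius $(1-|z_1|)/2$, and rescale to $\bD$. Put $Q=|f'(0)|_\omega$ and $\lambda=\lambda_Z(f(0))$. Then $|f'|_\omega\le2Qe^{3(\lambda_Z-\lambda)}$.

We may assume $Q\ge1$. Since $e^{-\lambda_Z}$ is Lipschitz on $\ol U$, we get $|f'|_\omega\le16Q$ for $|z|\le e^{-\lambda}/CQ$. Thus $T_f(1)\le a(\log Q+\lambda)+C$. Now \eqref{eq:sesh} gives $\log Q\le3\lambda+C$, as required.
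\end{proof}

\section{From sequences of discs to valuations}\label{sec:val}

\begin{thm}\label{thm:solvable}
For each $d$ there are $C$ and $Z$ such that all multidiscs of degree $d$ in $\ol U$ satisfy
\[
T_f(r)\le C\Bigl(S_f(r,R)+\sum_iT(R,q_i\circ f)\Bigr).
\]
\end{thm}

\subsection{Framed discs}
Given a multidisc and $r<1$, put $\Omega=\{|z|<r\}\subset Y$. Let $\cG=\cG_r$ be the Green potential of $f^*\omega$ on $\Omega$. Thus $dd^c\cG=-f^*\omega$, $\cG=0$ on $\partial\Omega$, and $\sum_{z(y)=0}\cG(y)=T_f(r)$. For each $Z$ the function $\lambda_Z+C\cG$ is superharmonic.

\begin{dfn}
A \emph{framed disc} consists of a multidisc, a radius $r$, and a continuous function $\Lambda:\ol\Omega\to[1,\infty]$ that is superharmonic on $\Omega$ and has the following property. Every $y\in\ol\Omega$ with $\Lambda(y)<\infty$ is the centre of a disc $\Delta_y\subset Y$, of radius $e^{-\Lambda(y)}$ in the coordinate $z$, such that
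\begin{equation}\label{eq:frame}
f(\Delta_y)\subset U,\qquad \sup_{\Delta_y}|q_i\circ f|\le e^{\Lambda(y)},\qquad
\int_{\Delta_y}\log\frac{e^{-\Lambda(y)}}{|z-z(y)|}\,f^*\omega\le\cG(y)+\Lambda(y).
\end{equation}
\end{dfn}
Adding a positive constant to $\Lambda$ preserves these conditions.

\begin{prop}\label{prop:key}
There are $C$ and $Z$ such that $\cG\le C(\Lambda+\lambda_Z)$ on every framed disc.
\end{prop}

\begin{proof}[Derivation of Theorem \ref{thm:solvable}]
On $\{|z|<R\}$ let $\sigma$ be the Poisson integral of $\max\log^+|q_i\circ f|$, the maximum being over $i$ and the sheets, plus the Green potential of $\cB_f$. Here each point of $\cB_f$ is weighted by the maximum of $1$ and the pole orders of the $q_i\circ f$ above it. Then $\sigma\ge\log^+|q_i\circ f|$ and $\sigma(0)\le N_f(R)+\sum_iT(R,q_i\circ f)$.

If $|z|\le r$, the disc of radius $(R-r)e^{-\sigma(z)}$ about $z$ misses $\cB_f$. By Harnack's inequality, $\sigma\le3\sigma(z)$ on the disc of half this radius. Hence
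\[
\Lambda=1+\log\frac2{R-r}+(\cG_R-\cG_r)+3\sigma
\]
is a framing. Apply Proposition \ref{prop:key} at the points over $0$ and sum. This gives the desired inequality with the extra term $C(T_f(R)-T_f(r))$. Lemma \ref{lem:absorb}, with $\theta=C/(1+C)$, removes that term.
\end{proof}

From now until the end of \S\ref{sec:alg} we assume that Proposition \ref{prop:key} is false.

\subsection{The ideal of approximate differential equations}
Fix a countable algebraically closed field $K_0\subset\bC$. We take it large enough to define $U\subset\ol U$, the map $q$, the subvarieties in the definition of bigness, and the divisors of Lemma \ref{lem:area} for integral $a$. From now on all $Z$ are defined over $K_0$.

Let $K$ be an algebraic closure of $K_0(U)$, with transcendence basis $(x_i)$. Let
\[
\cR=K[x_i^{(j)}:j\ge1]
\]
be the countable ring of jet differentials, with its natural $K_0$-derivation $\delta$.

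A \emph{marked point} of a framed disc is a point $y\in\ol\Omega$ with $\Lambda(y)<\infty$, together with compatible lifts of $f(y)$ to the normalizations of $U$ in the finite subextensions of $K$. An element $\gamma\in\cR$ defines a holomorphic germ at $y$, provided $f(y)$ avoids a divisor depending on $\gamma$. The derivation $\delta$ becomes $d/dz$. The germ continues meromorphically to a finite ramified cover of $Y$. When finitely many $\gamma$ are involved, we pass to such a cover and pull back $\Omega,\cG,\Lambda$.

\begin{lem}\label{lem:jets}
Let $\gamma\in\cR$ and $\varepsilon>0$. There are $C$ and $Z$ with the following property. At any marked point where $\theta=\varepsilon\cG+C(\Lambda+\lambda_Z)$ is finite, $\gamma$ is holomorphic on the disc of radius $e^{-\theta}$, and $|\gamma|,|f'|_\omega\le e^\theta$ there.
\end{lem}
\begin{proof}
By \eqref{eq:frame}, $f$ has area at most $a$ on the disc of radius $\rho=\exp(-\Lambda-(\cG+\Lambda)/a)$ about the point $y$. Lemma \ref{lem:area} gives $|f'|_\omega\le2\rho^{-1}e^{C\lambda_Z}$ on half of this disc. So $\lambda_Z$ increases by at most $1$ within the radius $\rho e^{-C\lambda_Z(y)}$. Enlarge $Z$ to contain the poles and branch loci of the $x_i$ and of the coefficients of $\gamma$. Cauchy's estimates give the result when $a$ is large.
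\end{proof}

A sequence of marked points $y_n$ of framed discs is \emph{admissible} if, with $T_n=\cG(y_n)$,
\[
\Lambda(y_n)+\lambda_Z(y_n)=o(T_n)\quad\text{for every }Z,
\]
and $\lim T_n^{-1}\log|\gamma(y_n)|\in[-\infty,\infty]$ exists for all $\gamma\in\cR$. The last condition can always be arranged on a subsequence. Admissible sequences exist because Proposition \ref{prop:key} is assumed false.

By Lemma \ref{lem:jets} all these limits are at most $0$. Therefore the $\gamma$ with negative limit form a prime ideal of $\cR$, the \emph{ideal of the sequence}.

\begin{lem}
The set of ideals of admissible sequences has a minimal element.
\end{lem}
\begin{proof}
As $\cR$ is countable, the intersection of a chain is that of a decreasing sequence $\kp_1\supset\kp_2\supset\cdots$ in it. Choose a sufficiently late term of a sequence with ideal $\kp_j$, for each $j$. The resulting diagonal sequence satisfies $\Lambda+\lambda_Z+|\log|\gamma||=o(\cG)$ for all $Z$ and all $\gamma\notin\bigcap\kp_j$. A subsequence is admissible, with ideal contained in $\bigcap\kp_j$. Apply Zorn's lemma.
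\end{proof}

Fix an admissible sequence $(y_n)$ whose ideal $\kp$ is minimal.

\subsection{Cutting the discs}
Enumerate the units $\gamma_1,\gamma_2,\dots$ and the non-units $w_1,w_2,\dots$ of the local ring $\cR_\kp$, and the hypersurface sections $Z_1,Z_2,\dots$. Put
\[
\cL_j=\Lambda+\log(1+\cG)+\sum_{i\le j}\bigl(\lambda_{Z_i}+\bigl|\log|\gamma_i|\bigr|\bigr).
\]
For fixed $j$ and large $n$, the point $y_n$ lies in the open set
\begin{equation}\label{eq:cut}
|z|<r,\qquad\cL_j<1+\max\cG,\qquad|w_i|<e^{-j\cL_j}\quad(i\le j)
\end{equation}
of a cover of the $n$-th framed disc. Let $\Omega_{j,n}$ be its connected component containing $y_n$. Let $\nu=\nu_{j,n}$ be harmonic measure on $\partial\Omega_{j,n}$ seen from $y_n$. Harmonic measure is compatible with finite covers, so integrals do not depend on the cover used. Put
\[
T_{j,n}=\cG(y_n)-\int\cG\,d\nu\in[0,T_n].
\]
By superharmonicity and the concavity of the logarithm, as $n\to\infty$,
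\begin{equation}\label{eq:means}
\int\lambda_Z\,d\nu\le CT_{j,n}+o(T_n),\qquad
\int\bigl(\Lambda+\log(1+\cG)+\log\lambda_Z\bigr)\,d\nu=o(T_n).
\end{equation}

\begin{lem}\label{lem:restart}
For every $j$ one has $\liminf_nT_{j,n}/T_n>0$.
\end{lem}
\begin{proof}
Otherwise we may assume that $T_{j,n}=o(T_n)$. Then $\int\cG\,d\nu\sim T_n$, and $\int\lambda_Z\,d\nu=o(T_n)$ for all $Z$. Lemma \ref{lem:jets} gives $\int\log^+|\gamma|\,d\nu=o(T_n)$ for every $\gamma\in\cR$.

Let $\gamma\notin\kp$. For suitable $Z$ and $C$, the function $\log|\gamma|-\lambda_Z-C\cG$ is subharmonic on $\Omega_{j,n}$. Hence
\[
\int\log|\gamma|\,d\nu\ge\log|\gamma(y_n)|-\lambda_Z(y_n)-CT_{j,n}=-o(T_n).
\]
It follows that $\int\cL_J\,d\nu=o(T_n)$ for every $J$. If $J_n\to\infty$ slowly, there are therefore marked points $y_n'\in\partial\Omega_{j,n}$ with $\cG(y_n')>J_n\cL_{J_n}(y_n')$. A subsequence of $(y_n')$ is admissible, with an ideal $\kp'\subset\kp$.

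At $y_n'$ the first two inequalities of \eqref{eq:cut} are strict. So, on a subsequence, some $w_i$ with $i\le j$ satisfies $\log|w_i(y_n')|=-j\cL_j(y'_n)=-o(\cG(y_n'))$. Its numerator lies in $\kp$ but not in $\kp'$. This contradicts minimality.
\end{proof}

\begin{lem}
The ideal $\kp$ is stable under $\delta$.
\end{lem}
\begin{proof}
Suppose $w\in\kp$ and $\delta w\notin\kp$. By Lemma \ref{lem:jets} there are $\theta_n\to\infty$, with $\theta_n=o(T_n)$, such that $|w'(y_n)|\ge e^{-\theta_n}$, and $|w|,|f'|_\omega\le e^{\theta_n}$ within the radius $e^{-\theta_n}$ of $y_n$. By Taylor's formula, $|w|\ge e^{-7\theta_n}$ on the circle of radius $e^{-5\theta_n}$.

Replace $\Lambda$ by $\Lambda+7\theta_n$. The sequence stays admissible with ideal $\kp$. For large $j$, the new domain $\Omega_{j,n}$ lies inside this circle. So $T_{j,n}=O(1)$, contrary to Lemma \ref{lem:restart}.
\end{proof}

Thus the residue field $\kappa$ of $\cR_\kp$ is a differential field containing $K$. Let $\ol\kappa$ be its algebraic closure.

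\subsection{A Liouville theorem}
Call a non-negative function $\varphi$ of marked points \emph{negligible} if
\[
\limsup_{j\to\infty}\ \limsup_{n\to\infty}\ \frac1{T_{j,n}}\int\varphi\,d\nu_{j,n}=0.
\]
By \eqref{eq:means} and Lemma \ref{lem:restart}, the functions $\Lambda$, $\log(1+\cG)$ and $\log\lambda_Z$ are negligible. Call $\gamma\in\cR_\kp$ \emph{small} if $\log^+|\gamma|$ is negligible. Small elements form a ring, which contains the maximal ideal by \eqref{eq:cut}. So we may speak of small elements of $\kappa$.

\begin{lem}\label{lem:small}
The small elements of $\kappa$ form a field. It contains the constants of $\kappa$ and does not contain $K_0(U)$.
\end{lem}
\begin{proof}
A unit $\gamma$ has no zeros or poles on $\ol\Omega_{j,n}$ for large $j$. Hence $\int\log|\gamma|\,d\nu=\log|\gamma(y_n)|=o(T_n)$, and $1/\gamma$ is small if $\gamma$ is.

If $\delta\gamma$ is a non-unit, then $|\gamma'|\le1$ on $\Omega_{j,n}$ for large $j$. So $|\gamma|^2-|z|^2$ is superharmonic and $\int|\gamma|^2d\nu\le|\gamma(y_n)|^2+1$. Hence $\gamma$ is small.

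Finally, let $\mathbf x$ be the vector formed by $1$ and the affine coordinates of $\ol U$. For large $j$, the function $\log\|\mathbf x\|+\cG$ is harmonic on $\Omega_{j,n}$. Thus $\int\log\|\mathbf x\|\,d\nu\ge T_{j,n}$, and some coordinate is not small.
\end{proof}

A \emph{gauge} is a finite sum of functions $\Lambda$, $\log(1+\cG)$, $\log\lambda_Z$ and $\log^+|\gamma|$ with $\gamma$ small. There are countably many gauges, and each is negligible.

Fix an ultrapower ${}^*\bC$ with respect to a non-principal ultrafilter on $\mathbb N$. Consider a sequence of marked points $p_i\in\partial\Omega_{j_i,n_i}$ with $j_i\to\infty$. Evaluation gives a ring homomorphism $\cR_\kp\to{}^*\bC$. Define valuation rings $\ko\subset\mathfrak O$ of ${}^*\bC$ by
\begin{align*}
\mathfrak O&=\{(t_i):\log^+|t_i|\le j\cL_j(p_i)\text{ for some fixed }j\},\\
\ko&=\{(t_i):\log^+|t_i|\le\varphi(p_i)\text{ for some gauge }\varphi\}.
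\end{align*}
Such conditions are required for almost all $i$. By \eqref{eq:cut}, the map $\cR_\kp\to\mathfrak O$ is local. So it embeds $\kappa$ in the residue field of $\mathfrak O$, which is algebraically closed. Choose an extension of this embedding to $\ol\kappa$.

We call these data a \emph{test}. The image of $\ko$ defines an additive valuation $v$ on the residue field, and hence on $\ol\kappa$. We denote the test by $v$.

\begin{prop}\label{prop:liouville}
The set $\mathbf s=\{\gamma\in\ol\kappa:v(\gamma)\ge0\text{ for all tests }v\}$ is an algebraically closed field. It contains the constants of $\ol\kappa$ and does not contain $K_0(U)$.
\end{prop}
\begin{proof}
Small elements lie in $\mathbf s$ by definition. Let $\gamma\in\cR_\kp$ be not small, and let $\varphi_i$ be the sum of the first $i$ gauges. For each $i$, the inequality $\log^+|\gamma|\le\varphi_i$ fails at a point $p_i\in\partial\Omega_{j_i,n_i}$ with $j_i\ge i$. This gives a test with $v(\gamma)<0$. So $\mathbf s\cap\kappa$ is the field of small elements.

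All extensions to $\ol\kappa$ are allowed in a test. Thus the minimal polynomial over $\kappa$ of an element of $\mathbf s$ has coefficients in $\mathbf s\cap\kappa$. Hence $\mathbf s$ is the algebraic closure of this field. Apply Lemma \ref{lem:small}.
\end{proof}

Put
\[
\ko_v^\delta=\{\gamma\in\ol\kappa:v(\delta^j\gamma)\ge0\text{ for all }j\ge0\},\qquad k=\bigcap_v\ko_v^\delta.
\]
Each $\ko_v^\delta$ is a local differential ring, and $k$ is the largest differential subfield of $\mathbf s$. The field $k$ is algebraically closed. Its field of constants $k^\delta$ is also that of $\ol\kappa$.

A $\ol\kappa$-point of a $k$-variety is \emph{integral} if it is an $\ko_v^\delta$-point for every test. Integral points of affine varieties are $k$-rational.

\section{Differential algebra on torus bundles}\label{sec:alg}

\subsection{A subvariety of log general type}
Given a test, call $\gamma\in\cR$ \emph{controlled} if there is a real $M\ge2$ in $\ko$ such that the germ of $\gamma$ at $p_i$ is holomorphic and bounded by $M_i$ on the disc of radius $1/M_i$. We suppress the index $i$ from now on. By Cauchy's estimates, controlled elements lie in $\ko_v^\delta$.

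Let $k_0\subset K\cap k$ be the ring of elements of $K$ that are controlled for every test. It contains $K_0$ and, by \eqref{eq:frame}, the $q_i$. A non-zero $g\in k_0$ has $v(g)=0$ for all tests, so $1/g$ is controlled on a smaller disc. Applying this to discriminants shows that roots of polynomials over $k_0$ are controlled. Thus $k_0$ is an algebraically closed field.

Let $\xi\in U(K)$ be the generic point. Take a desingularization of the Zariski closure of $\xi$ in $U_{k_0}$. Let $V$ be \emph{any} connected finite \'etale cover of it, and lift $\xi$ to $V(K)$. Then $\dim V>0$, since $K_0(U)\not\subset\mathbf s$.

Spread $V$ out to a family $\mathcal V\to S$, where $S$ is a smooth affine $K_0$-variety with $K_0[S]\subset k_0$. We enlarge $K_0[S]$ whenever finitely many further objects over $k_0$ have to be spread out. The morphism $\mathcal V\to U$ is dominant and generically finite. By easy addition, $V$ is of log general type.

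Through a $K_0$-embedding $k_0\to\bC$ we also view $V$ as a complex variety. Its image in $U$ lies in no proper $K_0$-subvariety, and $q$ is constant on it. So the restriction of $\varrho$ to $\pi_1(V)$ is big and virtually solvable.

For every test, $f$ lifts holomorphically to $\mathcal V$ on a disc of radius $1/M$ with $M\in\ko$. Indeed, the coordinates of $S$ are controlled, so $f$ lifts to the closed image of $\mathcal V$ in $U\times S$. It then lifts through the desingularization and the \'etale cover.

\subsection{Bounds for jets}
Let $P\to A$ be a torsor under a split torus $\bT$ over an abelian variety, all defined over $k_0$. Let $\ol\bT$ be a smooth projective toric compactification, and put $\ol P=P\times^\bT\ol\bT$.

\begin{lem}\label{lem:control}
Let $a:V\to P$ be a $k_0$-morphism, and let $v$ be a test. Let $W\subset\ol P$ be an affine open set containing the centre of $v$ for the point $a(\xi)$. Then $g(a(\xi))$ is controlled for every $g\in k_0[W]$. If $t_i$ are fibre coordinates of $P$ over an open set containing the image of $W$, then the $\delta t_i/t_i$ are controlled too.
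\end{lem}
\begin{proof}
In this proof $M$ is an element of $\ko$ that may increase from line to line. Spread $\ol P$ out over $S$. The logarithmic tangent bundle of the total space is an iterated extension of trivial bundles. Give it the semi-algebraic metrics $|\cdot|_\varepsilon$ of \S\ref{sec:unip}, and let $\omega$ be a Fubini--Study form on the total space. A locally bounded semi-algebraic function on this space is bounded by a polynomial in the coordinates of $S$. So it is bounded by $M$ along $F=a\circ f$.

By \eqref{eq:fmt} and \eqref{eq:frame}, a rational function on $\mathcal V$ has characteristic at most $C(\cG+\Lambda+\lambda_Z)\in\ko$ on our disc. Halve the disc and rescale it to $\bD$. Lemma \ref{lem:ldl}(i) then gives
\[
\int_\bD F^*\omega+\int_\bD|F'|_1^{2/3}\,dA\le M.
\]
We can therefore choose $\varepsilon$ with $1/\varepsilon\in\ko$ so that $dd^c\log|F'|_\varepsilon\ge-\mu$. Here $\mu$ is a positive measure of mass at most $\frac12$, and $\mu\le M|F'|_\varepsilon^2\,dA$.

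Let $z_1$ maximize $(1-|z|)^6|F'|_\varepsilon$. Put $Q=|F'(z_1)|_\varepsilon$ and $\rho=(1-|z_1|)/2$, and assume $Q\ge1$. On the disc of radius $\rho$ about $z_1$ we have $\mu\le MQ^2dA$. So the logarithmic potential of $\mu$ on this disc is at most $\frac12\log Q+\log M$ at $z_1$. The sub-mean value inequality gives
\[
\log Q\le\tfrac32\log(M/\rho^2)+\tfrac12\log Q+\log M.
\]
Hence $\rho^6Q\le M$, and so $|F'|_1\le M$ for $|z|\le\frac12$.

While $F$ stays in $W$, the derivatives of the coordinates of $W$ are now bounded by $M$ times a polynomial in these coordinates. Their initial values lie in $\ko$. So they stay bounded on a disc of radius $1/M$. The last assertion follows because $dt_i/t_i$ is a logarithmic form on $W$.
\end{proof}

We record a consequence.
\begin{equation}\label{eq:rigid}
\parbox{.85\textwidth}{\emph{A $k_0$-morphism from $V$ to an abelian variety or to $\bG_m$ that sends $\xi$ to a $k$-point is constant.}}
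\end{equation}
Indeed, a $k_0$-chart containing this point contains the centre of every test. By Lemma \ref{lem:control} the point is $k_0$-rational, and $\xi$ is generic over $k_0$.

\subsection{Construction of a derivation}
Let $\ol V$ be a smooth compactification of $V$ with simple normal crossing boundary, and let $A=\operatorname{Alb}(\ol V)$. Consider the pairs $(L,\Delta)$, where $L\in\Pic(A)$, the divisor $\Delta$ is supported on the boundary, and $L$ pulls back to $\cO(\Delta)$. Since $\Pic^0(A)=\Pic^0(\ol V)$, such a pair is determined by $\Delta$ and the N\'eron--Severi class of $L$. So the pairs form a lattice.

Let $\bT$ be the torus with this character lattice. Let $P\to A$ be the $\bT$-torsor that associates the bundle $L$ to the character $(L,\Delta)$. The trivializations over $V$ give a morphism
\[
a:V\to P.
\]
The pairs with $L\in\Pic^0(A)$ define the quasi-Albanese variety of $V$, which is thus a quotient of $P$. By \eqref{eq:rigid},
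\begin{equation}\label{eq:noquot}
\text{\emph{the image of $\xi$ in a non-zero quotient of $A$ is never a $k$-point.}}
\end{equation}

We now extend scalars to $k$. For a smooth $k$-variety $W$, let $J(W)\to W$ be the torsor under the tangent bundle whose sections are the derivations of $\cO_W$ extending $\delta|_k$. A point $x$ with values in a differential $k$-algebra has a canonical lift $\nabla x$ to $J(W)$. It is \emph{horizontal} for a derivation if the corresponding section passes through $\nabla x$. If $x$ is integral, so is $\nabla x$. By Lemma \ref{lem:control}, the image $\xi_A$ of $\xi$ in $A$ is integral, and so is the image of $\nabla a(\xi)$ in $J(P)/\bT$.

Let $\mathcal N\subset H^1(A,\cO_A)$ consist of the classes of $\bG_a$-torsors having an integral point over $\xi_A$. This is a $k$-subspace. Let $G\to A$ be the fibre product of the torsors in a basis of $\mathcal N$, with an integral point $\xi_G$ over $\xi_A$. Then $G$ is a commutative algebraic group, $H^0(G,\cO_G)=k$, and $H^1(A,\cO_A)\to H^1(G,\cO_G)$ is surjective; see \cite[Proposition 2.3]{Bri09} and \cite[\S4]{Bri13}. Put
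\[
Q=P\times_AG,\qquad\ol Q=\ol P\times_AG,\qquad\hat\xi=(a(\xi),\xi_G).
\]

\begin{lem}
The derivation $\delta|_k$ extends to $G$, and further to a $\bT$-invariant derivation of $Q$, so that $\hat\xi$ is horizontal. This derivation is regular on $\ol Q$.
\end{lem}
\begin{proof}
Consider a $\bG_a$-torsor over $G$ with an integral point over $\xi_G$. It comes from a torsor over $A$, whose class must lie in $\mathcal N$. So it is trivial. The fibre coordinate of the point lies in $k$, so some section passes through the point.

Apply this to the torsor $J(G)\to G$ under the vector group $\Lie G$, and to $\nabla\xi_G$. We get the derivation of $G$. Next pull back the $\Lie\bT$-torsor $J(P)/\bT\to J(A)$ along $G\to J(G)\to J(A)$, and apply the same remark. We get a derivation of $Q$. Locally it satisfies $\delta t_i\in t_i\cO_G$, so it extends to $\ol Q$.
\end{proof}

We denote these derivations by $\delta$. A subvariety is \emph{invariant} if its ideal is stable under $\delta$. Zariski closures of horizontal points are invariant. So are the irreducible components of the zero set of a $\delta$-stable ideal.

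\subsection{Invariant subvarieties}

\begin{lem}\label{lem:invG}
The point $\xi_G$ is generic in $G$. Every irreducible invariant subvariety $W\subsetneq G$ lies in a fibre of a surjective homomorphism $G\to G'$, where $G'$ is an extension of a non-zero quotient $A'$ of $A$ by $\bG_a$.
\end{lem}
\begin{proof}
\emph{Step 1. Constant quotients.}
Let $A'\ne0$ be a quotient of $A$ that descends to $k^\delta$. Then $J(A')=A'\times\Lie A'$ and $\nabla x=(x,l(x))$. Here the logarithmic derivative $l$ is a homomorphism whose kernel consists of the constant points. The composite $G\to J(G)\to\Lie A'$ is a constant $\alpha$. So the image in $A'$ of every horizontal point of $G$ has logarithmic derivative $\alpha$. We claim that
\begin{equation}\label{eq:alpha}
\alpha\notin l(A'(k)).
\end{equation}
Otherwise the image of $\xi$ would differ from a $k$-point by a $k^\delta$-point, contrary to \eqref{eq:noquot}.

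\smallskip\noindent\emph{Step 2. $W$ is contracted in a non-zero quotient of $A$.}
Suppose not. Let $H\subset G$ be the stabilizer of $W$, and let $A'$ be the quotient of $A$ by the image of $H$. If $A'=0$, then $G/H$ is affine, hence trivial, and $W=G$. So $A'\ne0$.

Write $\delta=\delta_0+\zeta$, where $\zeta$ is an invariant vector field and the origin is horizontal for $\delta_0$. Addition $G\times G\to G$ is compatible with $\delta_0$, because the discrepancy is a regular map to $\Lie G$ vanishing at the origin. Therefore translation by a horizontal point carries $\delta_0$ to $\delta$.

Consider the differential module $E_m=\cO_{G,0}/\mathfrak m^m$ over $k$. Send a smooth point $w\in W$ to the ideal of $W-w$ in $E_m$. This is a morphism to a Grassmannian. By noetherianity, for large $m$ its fibres are the $H$-orbits. Hence $W\to A'$ factors rationally through it.

The generic point $\eta\in W(k(W))$ is horizontal, so its ideal is a differential submodule of $E_m\otimes k(W)$. Let $F$ be a Picard--Vessiot field of $E_m$. It has constants $k^\delta$ and is the function field of a connected linear algebraic group over $k$ \cite[\S\S1.3--1.4]{PS03}. Over the compositum $F\cdot k(W)$ the module is trivial, so the submodule is defined over the constants in a horizontal basis. Thus the image $\eta'\in A'$ of $\eta$ is rational over $F\cdot k^\delta(W_1)$, where $k^\delta(W_1)$ is a field of constants and $W_1$ is smooth and projective over $k^\delta$.

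These two fields are linearly disjoint over $k^\delta$. Rational maps from connected linear groups to abelian varieties are constant. So $\eta'$ comes from a morphism $(W_1)_k\to A'$. By our supposition, its image generates $A'$. Hence $A'$ is a quotient of $\operatorname{Alb}(W_1)_k$, and it descends to $k^\delta$ together with the quotient map. The point $\eta'$ is then the sum of a $k$-point and a constant point. This contradicts \eqref{eq:alpha}.

In view of \eqref{eq:noquot}, this step also shows that $\xi_G$ is generic.

\smallskip\noindent\emph{Step 3. Construction of $G'$.}
Let $W$ be contracted to $b\in A'(k)$, with $A'\ne0$. The morphism $G\to J(G)\to J(A')$ contracts $W$ to $\nabla b$. A projective variety to which $\delta|_k$ extends descends to $k^\delta$ \cite{Bui86}. So if $J(A')\to A'$ had a section, we would get $\alpha=l(b)$, contrary to \eqref{eq:alpha}.

Hence $J(A')$ has a quotient $G'$ that is a non-trivial $\bG_a$-torsor, that is, a non-split extension of $A'$. Up to a translation, $G\to G'$ is a homomorphism, since its defect is a regular function on $G\times G$. It is surjective because $G'$ is non-split.
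\end{proof}

\begin{lem}\label{lem:invQ}
The point $\hat\xi$ is generic in $Q$. In particular $a:V\to P$ is dominant. Every irreducible invariant subvariety of $\ol Q$ that dominates $G$ is stable under $\bT$.
\end{lem}
\begin{proof}
Put $F=k(\xi_G)$, and work on the geometric generic fibre of $\ol Q\to G$, over $\ol F\subset\ol\kappa$. The functions $t_i/t_i(\hat\xi)$ are killed by $\delta$. So over $\ol\kappa$ an invariant subvariety $W$ has the form $W^0\cdot\hat\xi$, with $W^0\subset\ol\bT$ defined over $k^\delta$.

Let $W_1$ be the $\ol F$-closure of $\hat\xi$ in the open orbit. Since $k^\delta\subset\ol F$, we get $W=W^0\cdot w$ for all $w\in W_1$. Taking $W=W_1$ shows that $W_1$ is an orbit of a subtorus $\bT_1$. It follows that every $W$ is stable under $\bT_1$. It remains to prove that $\bT_1=\bT$.

Let $\chi=(L,\Delta)$ be a character trivial on $\bT_1$. In a rational frame of $L$, the element $c=\chi(\hat\xi)$ lies in $\ol F$, and $\delta c/c\in F$. So a power of $c$ is a constant multiple of its norm. After replacing $\chi$ by a multiple, $c$ is a horizontal rational section of $L$ over $G$. Its divisor is invariant. By Lemma \ref{lem:invG}, proper invariant subvarieties have codimension at least two, so this divisor is zero.

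Since $\Pic(G)=\Pic(A)$ and $H^0(G,\cO_G)=k$, the bundle $L$ is trivial, and $\chi:P\to\bG_m$ sends $a(\xi)$ to a $k$-point. By \eqref{eq:rigid} it is constant on $V$. So $\Delta=0$ and $\chi=0$.
\end{proof}

\subsection{Use of the solvable monodromy}

\begin{lem}\label{lem:finite}
After replacing $V$ by a finite \'etale cover, $a:V\to P$ is generically finite.
\end{lem}
\begin{proof}
We work over $\bC$, and assume that the Zariski closure $H$ of $\varrho(\pi_1(V))$ is connected and solvable.

\smallskip\noindent\emph{Step 1. $H$ is nilpotent.}
Otherwise a maximal torus acts non-trivially on the abelianized unipotent radical, and $H$ surjects onto $\bG_m\ltimes\bG_a$. This gives a character $\chi$ of $\pi_1(V)$ of infinite order with $H^1(V,\bC_\chi)\ne0$. By \cite[Theorem 1]{ACM13}, a character with non-zero $H^1$ is torsion, or is the pull-back of a character with non-zero $H^1$ under a surjective morphism to an orbifold curve.

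The fundamental group of this orbifold is not virtually abelian, since $\chi$ has infinite order. So the orbifold is hyperbolic, and a finite \'etale cover of $V$ dominates a curve of genus at least two. The Albanese map of this cover is not dominant. This contradicts Lemma \ref{lem:invQ}, which holds for every cover.

\smallskip\noindent\emph{Step 2. $a^*$ is bijective on $H^1(\cdot,\bQ)$ and injective on $H^2(\cdot,\bQ)$.}
On $H^1$ it is injective by dominance. It is surjective because the quasi-Albanese map factors through $P$.

The kernel on $H^2$ is a mixed Hodge structure. It has $F^2=0$, because logarithmic two-forms pull back injectively and inject into cohomology. So it is pure of type $(1,1)$. Now $W_2H^2(P)$ is the image of $H^2(\ol P)$, and hence of $H^2(A)$. A class in the kernel is therefore, up to a multiple, the pull-back of $c_1(L)$ with $L\in\Pic(A)$. On $\ol V$ this class is a rational combination of boundary divisors. After taking a power and twisting by $\Pic^0(A)$, the bundle $L$ belongs to a character $(L,\Delta)$. So it is trivial on $P$, and the class vanishes.

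\smallskip\noindent\emph{Step 3.}
By Step 2 and Stallings' theorem \cite{Sta65}, $\pi_1(V)\to\pi_1(P)$ induces isomorphisms on the rational lower central quotients. So its kernel dies in every torsion-free nilpotent quotient of $\pi_1(V)$. By Step 1, each component of a general fibre of $a$ has finite image under $\varrho$. As $\varrho$ is big, the general fibre is finite.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
Now $a:V\to P$ is dominant and generically finite, and $V$ is of log general type. We shall construct a function that violates Proposition \ref{prop:liouville}.

\smallskip\noindent\emph{Step 1. Pluricanonical forms.}
Let $\Theta$ be a nowhere vanishing logarithmic top form on $\ol P$; it does not depend on $\ol\bT$. Choose $N$ and generators $h_0=1,h_1,h_2,\dots$ of $k_0(V)$, finitely many, such that the $h_i\,a^*\Theta^{\otimes N}$ are logarithmic pluricanonical forms. For a test put
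\[
\mu(v)=\max_i\bigl(-v(h_i)\bigr)\ge0.
\]

Choose a reduced divisor $E\subset P$ such that $a$ is finite over $P\setminus E$, and such that $a^*E$ has multiplicity at least two along each component of the ramification divisor. For a contracted component, this is arranged by passing two components of $E$ through its image. Choose $\ol\bT$ by refining the normal fan of the Newton polytope of $E$ on the generic fibre of $P\to A$. On that fibre the closure $\ol E$ contains no $\bT$-orbit.

If $e$ is a local equation of $\ol E$, then $e^bh_i$ is integral over $\cO_{\ol P}$, for a fixed large $b$. This can be checked in codimension one, and is clear on $P$. Along a divisor lying over a boundary divisor of $\ol P$, the form $a^*\Theta$ has a simple pole, so $h_i$ is regular there.

\smallskip\noindent\emph{Step 2. Two auxiliary sections.}
Pull $\ol E$ back to $\ol Q$. The ideal $\kb=(e,\delta e,\delta^2e,\dots)$ is generated by the $\delta^je$ with $j\le J$, for a fixed $J$. The components of its zero set are invariant and lie in $\ol E$. By Lemma \ref{lem:invQ} they do not dominate $G$. By Lemma \ref{lem:invG}, each lies over a point of some group $G'$, and so has codimension at least two.

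An ample bundle on $A'$ has an infinite-dimensional space of sections on $G'$. Indeed, the direct image is an infinite successive extension of copies of that bundle, whose $H^1$ vanishes. So there are non-zero sections vanishing to any order at a given point. Taking products, we find a line bundle $L_0$ on $\ol P$ such that
\begin{equation}\label{eq:s0}
\text{for every $m$ there is a non-zero }s_0\in H^0(\ol Q,L_0\otimes\kb^m).
\end{equation}

No component of $\ol E$ is invariant. Hence the scheme $\Gamma=\{e=\delta e=0\}\subset\ol Q$ has codimension at least two. Complete the affine bundle $\ol Q\to\ol P$ to a projective bundle $\hat Q$ of dimension $n$, with divisor at infinity $D_\infty$. Let $\mathcal I$ be the ideal of the closure $\hat\Gamma$ of $\Gamma$. Let $\hat L$ be ample on $\hat Q$. Its restriction to $\ol Q$ comes from a bundle $L$ on $\ol P$.

Choose $c$ such that $\delta$ increases pole orders along $D_\infty$ by at most $c$. Then $\exp(t\delta)$ is an automorphism of the sheaf of truncated polynomial rings
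\[
\mathcal A=\bigoplus_{j<m}\cO(cjD_\infty)\,t^j,
\]
and it induces the identity on the graded pieces. So the coherent sheaf $\mathcal A/\exp(t\delta)(\mathcal I\mathcal A)$ is filtered with quotients $\cO_{\hat\Gamma}(cjD_\infty)$. Its twist by $\hat L^\ell$ has $O(m(\ell+m)^{n-2})$ sections. For any fixed ratio $m/\ell$ and large $\ell$, this is less than $h^0(\hat L^\ell)$. We obtain a non-zero $s\in H^0(\ol Q,L^\ell)$ such that, locally in $\cO_{\ol Q}[t]$,
\begin{equation}\label{eq:s}
s\in\Bigl(\sum_{j<m}\delta^je\,\frac{t^j}{j!},\ \ \sum_{j<m}\delta^{j+1}e\,\frac{t^j}{j!},\ \ t^m\Bigr).
\end{equation}

\smallskip\noindent\emph{Step 3. A local estimate.}
Fix a test $v$. It has a centre on $\ol Q$, because $\xi_G$ is integral. For a section of a line bundle, $v(s)$ denotes the valuation at $\hat\xi$ in a local frame at the centre. Choose an affine chart of $\ol P$ containing the centre, on which $\ol E=\{e=0\}$.

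Let $t$ be the coordinate $z$ centred at the test point, and put $\phi(t)=e(a(f(t)))$. By Lemma \ref{lem:control} and Step 1, there is $M\in\ko$ such that $\phi$ and the $\phi^bh_i$ are holomorphic and bounded by $M$ on $|t|\le1/M$. The map $f$ lifts to $\mathcal V$ on this disc. So the poles of $h_i$ there lie on the ramification divisor, and hence are multiple zeros of $\phi$.

Put $\beta=\max_{j\le J}|\phi^{(j)}(0)|$, so that $v(\beta)=v(\kb)$. Put $\rho=\beta M^{-J-2}/C$. On some circle of radius in $[\rho/2,\rho]$, the Taylor polynomial of $\phi$ of degree $J$ has modulus at least $c_J\beta\rho^J$. For large $C$ this is at least twice the remainder. So $|\phi|\ge\frac12c_J\beta\rho^J$ on the circle, and $\phi$ has at most $J$ zeros inside it.

Let $t_*$ be a multiple zero inside the circle that is nearest to $0$. If there is none, put $t_*=1$. The poles of $h_i$ inside the circle have total order at most $bJ$. By the maximum principle,
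\[
|h_i(0)|\le M\bigl(\tfrac12c_J\beta\rho^J\bigr)^{-b}|t_*|^{-bJ}.
\]
Therefore
\begin{equation}\label{eq:mu}
\mu(v)\le b(J+1)\bigl(v(\kb)+v(t_*)\bigr).
\end{equation}

If $t_*$ is a multiple zero, Taylor's formula shows that the two sums in \eqref{eq:s}, evaluated at $\hat\xi$ and $t=t_*$, have valuation at least $mv(t_*)$. So in all cases
\begin{equation}\label{eq:vs}
v(s)\ge m\,v(t_*),\qquad v(s_0)\ge m\,v(\kb).
\end{equation}

\smallskip\noindent\emph{Step 4. The contradiction.}
On a suitable projective model of $V$, the common polar divisor of the $h_i$ is a big Cartier divisor. Hence there are non-zero rational sections $u$ of $a^*L^{-1}$ and $u_0$ of $a^*L_0^{-1}$, and a constant $c_1$, with $v(u),v(u_0)\ge-c_1\mu(v)$ for all tests.

Choose $s$ as in \eqref{eq:s} and $s_0$ as in \eqref{eq:s0}, with $m\ge b(J+1)\bigl(c_1(\ell+1)+1\bigr)$. The element $g=(s\,s_0\,u^\ell u_0)(\hat\xi)$ of $\ol\kappa$ is non-zero by Lemma \ref{lem:invQ}. By \eqref{eq:mu} and \eqref{eq:vs}, $v(g)\ge\mu(v)$ for every test. So $g$ and all $gh_i$ lie in the field $\mathbf s$. Hence $K_0(U)\subset k_0(V)\subset\mathbf s$, contrary to Proposition \ref{prop:liouville}.

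This proves Proposition \ref{prop:key}, and with it Theorems \ref{thm:solvable} and \ref{thmD}. \qed

\section{Proof of Theorem \ref{thmA}}\label{sec:A}

We first treat the two cases of Theorem \ref{thm:CDY}(iii). In both, $\ol X$ is smooth with simple normal crossing boundary $D$.

\subsection{Variations of Hodge structures}
The argument here is the usual one based on negative curvature. We give it to keep track of the centre of the disc.

\begin{prop}\label{prop:vhs}
If $X$ carries a polarized integral variation of Hodge structures whose period map is generically finite onto its image, then $X$ satisfies {\rm(SMT)}.
\end{prop}
\begin{proof}
After a finite \'etale cover the local monodromies are unipotent. The Griffiths bundle then extends to a big line bundle $L$ on $\ol X$. Its Hodge metric and the dual metric have logarithmic growth along $D$; see \cite{Sch73} and \cite[\S6]{BBT23}. Its curvature form $\Theta$ is a pseudometric with holomorphic sectional curvature at most $-c<0$ \cite{GS69}. By the Schwarz lemma, $|\cdot|_\Theta\le C|\cdot|_{\log}$.

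Let $T_\Theta$ be the characteristic function of $f^*\Theta$. Take $r'$ and $\sigma$ from Lemma \ref{lem:ldl}, and put $u=\frac12\log(1+|f'|_\Theta^2)$. Away from $\cB_f$ we have $dd^cu\ge c'f^*\Theta-C\,dA$ with $c'>0$. The function $u-\sigma$ is bounded above near $\cB_f$, and is at most $C$ on $|z|=r'$. Jensen's formula gives $T_\Theta(r)\le C(\sigma(0)+1)$.

For large $m$ the bundle $L^m(-D)\otimes\cO(-1)$ has a non-zero section. As a section of $L^m\otimes\cO(-1)$ it has bounded Hodge norm. Jensen's formula for it gives $T_f(r)\le mT_\Theta(r)+C\lambda_Z(f)$. We conclude by Lemmas \ref{lem:ldl} and \ref{lem:absorb}.
\end{proof}

\subsection{Spectral covers}
To apply Theorem \ref{thm:solvable}, we must show that discs rarely meet the branch locus.

\begin{lem}\label{lem:leaf}
Let $B$ be a semi-abelian variety of dimension $n\ge1$. Let $\omega$ be a Fubini--Study form on a smooth projective equivariant compactification $\ol B$. Let $\tau$ be an invariant one-form that vanishes on no non-trivial semi-abelian subvariety. For each $\varepsilon>0$ there is a quasi-plurisubharmonic function $\varphi\le0$ on $B$, bounded outside each neighbourhood of $0$, such that
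\[
dd^c\varphi\ge-\varepsilon\omega-C\,i\tau\wedge\bar\tau,\qquad
C\log|x|-C\le\varphi(x)\le\log|x|+C\quad\text{near }0.
\]
Here $C$ depends on $\varepsilon$.
\end{lem}
\begin{proof}
Take linear coordinates $(x',\eta)$ near $0$ with $\tau=d\eta$. Vanishing to order $2m$ at $0$ on the leaf $\eta=0$ imposes $O(m^{n-1})$ conditions. So there is a non-zero $s\in H^0(\ol B,\cO(\ell))$ with this property, with $m/\ell$ as large as we like.

Let $\mathbf j$ be the $m$-jet of $s$ along the directions $\ker\tau$. It is a section of an iterated extension of copies of $\cO(\ell)$ on $\ol B$. Its zeros in $B$ are isolated. Indeed, $\tau$ vanishes on no algebraic curve, so a curve of zeros would be somewhere transverse to $\ker\tau$. There $s$ would have multiplicity greater than $m$, whereas B\'ezout's theorem bounds multiplicities by $\ell\deg\ol B$.

By \S\ref{sec:unip} we can choose the metric so that $\psi=\log\|\mathbf j\|$ satisfies $dd^c\psi\ge-2\ell\omega$. On a small box about $0$, this function is smooth away from $0$, and $\psi(x',0)\le m\log|x'|+C$.

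Let $\chi=\chi_1(x')\chi_2(\eta/t)$ be a cut-off function supported in the box, with $\chi_1,\chi_2$ equal to $1$ near $0$. Put $\psi_1(x',\eta)=\psi(x',(1-\chi)\eta)$. For small $t$, we have $dd^c\psi_1\ge-3\ell\omega$ along the leaves $\eta=\mathrm{const}$. This holds where $\chi_1=1$, because there $\psi_1$ restricts to $\psi$ on a nearby leaf. Elsewhere it holds because $\psi_1\to\psi$ in $C^2$ along the leaves as $t\to0$.

Define $m\varphi$ to be $\max(\psi_1,m\log|\eta|-C_0)$ on the box, and $\max(\psi,-C_0)$ outside. For large $C_0$, both equal $\psi$ near the boundary of the box. Near $0$ we have $\psi_1=\psi(x',0)$. Away from $0$, the function $\psi_1$ is smooth near the set where it attains the maximum. In both regions the leafwise bound and the Cauchy--Schwarz inequality give
\[
dd^c(m\varphi)\ge-4\ell\omega-C\,i\tau\wedge\bar\tau.
\]
The upper bound near $0$ is clear, and the lower bound follows from the \L ojasiewicz inequality. Take $4\ell/m\le\varepsilon$ and subtract a constant.
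\end{proof}

\begin{prop}\label{prop:spectral}
If $X$ is of log general type and has a full spectral cover, then $X$ satisfies {\rm(SMT)}.
\end{prop}
\begin{proof}
Let $U\subset X$ be the complement of the branch locus. It is of log general type. Its \'etale cover $\pi^{-1}(U)$ has a big abelian representation, coming from the semi-abelian variety. Inducing gives a big virtually abelian representation of $\pi_1(U)$. So $U$ satisfies (SMT), by Theorem \ref{thm:solvable} with constant $q$.

Let $\cB_f$ and $S_f$ refer to $X$. Let $N'(r)$ be the counting function of the points outside $\cB_f$ over which $f$ meets the branch locus. By Lemma \ref{lem:absorb}, it suffices to prove, for each $\varepsilon>0$ and with $Z$ depending on $\varepsilon$, that
\begin{equation}\label{eq:ram}
N'(r)\le\varepsilon T_f(R)+C_\varepsilon S_f(r,R).
\end{equation}

Fix one of the forms $\tau=\tau_i$. It defines a non-zero logarithmic form on a desingularization of $\Sigma$. Let $B$ be the quotient of the quasi-Albanese variety by the largest semi-abelian subvariety on which $\tau$ vanishes. Each component of the zero set of $\tau$ is contracted to a point of $B$. We treat one such point at a time, and translate it to $0$.

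Let $Y'$ be the normalization of $Y\times_{\ol X}\ol\Sigma$, and $F:Y'\to\ol B$ the induced map. Put $w=F^*\tau/dz$. Since $\tau$ is a section of $\pi^*\Omega_{\ol X}(\log D)$, the function $w$ is holomorphic away from $\cB_f$, and $|w|\le C|f'|_{\log}$. We have to count the points $p\in Y'$, not over $\cB_f$, at which $\tau$ vanishes and $F(p)=0$. At each of them $w(p)=0$.

Take $r'$ and $\sigma$ from Lemma \ref{lem:ldl}. On $\{|z|<r'\}\subset Y'$, let $\mathbf n$ be the Green potential of these points, and $\cG_F$ that of $F^*\omega$. The maximum principle gives $\log|w|+\mathbf n\le\sigma+C$. So $\mathbf n\le\sigma+C$ where $|w|\ge1$.

Let $\varphi$ be as in Lemma \ref{lem:leaf}. On the open set $\{|w|<1\}$, with the finitely many points over $\cB_f$ removed, the function
\[
\mathbf n+\varphi\circ F-\varepsilon\cG_F-C_\varepsilon(1-|z|^2)-\sigma-C
\]
is subharmonic and bounded above. It is at most $0$ where $|w|\ge1$ and where $|z|=r'$. So it is at most $0$ everywhere.

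Sum this inequality over the points above $z=0$. The sum of the values of $\mathbf n$ is $\sum_p\log^+(r'/|z(p)|)$. The values of $-\varphi\circ F$ are at most $C_\varepsilon\lambda_Z(f)$. Hence
\[
\sum_p\log^+\frac{r'}{|z(p)|}\le C\sigma(0)+\varepsilon T_F(r')+C_\varepsilon\lambda_Z(f).
\]
Together with \eqref{eq:fmt} and Lemma \ref{lem:ldl}, this gives \eqref{eq:ram} after rescaling $\varepsilon$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We prove that $X$ satisfies (SMT). We may replace $X$ by finite \'etale covers and proper modifications, and so assume it smooth. We may also assume that $\bK$ is finitely generated.

\smallskip\noindent\emph{Case 1: $\operatorname{char}\bK=0$.}
Embed $\bK$ in $\bC$, and assume that the Zariski closure $H$ of the image of $\varrho$ is connected. Let $H\to\prod H_i$ be its largest adjoint semisimple quotient, with $H_i$ simple. The kernel is solvable.

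By Theorem \ref{thm:CDY}(ii), we may assume that each $\pi_1(X)\to H_i$ is the pull-back of a big Zariski dense representation under a dominant morphism $X\to X_i$. By Theorem \ref{thm:CDY}(iii) and Propositions \ref{prop:vhs} and \ref{prop:spectral}, each $X_i$ satisfies (SMT).

Choose a hyperplane at infinity in each $\ol X_i$. Let $U\subset X$ be the complement of their preimages, and let $q$ consist of the pull-backs of all the affine coordinates. The hypotheses of Theorem \ref{thmD} hold for $U$. Since the $X_i$ satisfy (SMT), each $T(r,q_j\circ f)$ is at most $CS_f(r,R)$. A point at which $f$ lies in $X\setminus U$ is a pole of some $q_j\circ f$, so these points obey the same bound. Theorem \ref{thm:solvable}, applied to the radii $r$ and $(r+R)/2$, now gives (SMT) for $X$.

\smallskip\noindent\emph{Case 2: $\operatorname{char}\bK=p>0$.}
Let $V$ be a positive-dimensional subvariety through a very general point. The finitely generated linear group $\varrho(\pi_1(V^{\rm norm}))$ is infinite, so by Schur's theorem it has an element of infinite order. This element has an eigenvalue $t$ transcendental over $\mathbb F_p$. Embed $\bK(t)$ in a local field so that $|t|>1$. Over a finite extension, the semisimplification of $\varrho$ is reductive and unbounded on $V$.

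By Theorem \ref{thm:CDY}(i), the associated morphism from the spectral cover contracts no subvariety dominating $V$. Apply this repeatedly to a very general fibre of the product of the morphisms already obtained. After at most $\dim X$ steps, the compositum of the covers is a full spectral cover. Proposition \ref{prop:spectral} gives (SMT).

\smallskip\noindent\emph{The consequences.}
If $f(\bD)\subset X$ then $N_f=0$, and $R=(1+r)/2$ gives the first inequality of (i). Jensen's formula for a suitable linear form vanishing at $f(0)$ gives $\log|f'(0)|_\omega\le T_f(\frac12)+C$, and hence the second.

Composing with automorphisms of $\bD$, we see that every disc pulls the continuous pseudometric $e^{-C\lambda_Z}|\cdot|_\omega$ back to at most the Poincar\'e metric. So $d_X$ dominates the associated pseudodistance, which proves (ii). For (iii), apply the main inequality to $z\mapsto f(2rz)$ with the radii $\frac12$ and $\frac34$.
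\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
The variety $X$ is of log general type, by \cite[Theorem A]{CDY25b} in characteristic zero and by \cite[Theorem E]{DY25} in positive characteristic. For $\bK=\bC$, the proof of \cite[Theorem A]{CDY25b} also provides a big representation for a desingularization of $X^\sigma$. Apply Theorem \ref{thmA}.
\end{proof}

\begin{rem}\label{rem:sharp}
For the universal covering $f:\bD\to\bP^1\setminus\{0,1,\infty\}$, the function $T_f(r)$ grows like $\log\frac1{1-r}$. So the dependence on the radius is optimal.

Next blow up a point of a surface to which Theorem \ref{thmA} applies, and take general local coordinates at that point. For the lifts $f_t$ of the discs $z\mapsto(z,t)$, the value $T_{f_t}(\frac12)$ grows like $\log\frac1{|t|}$ as $t\to0$. On the other hand, $\lambda_Z(f_t(0))=O(\log\frac1{|t|})$. So the linear dependence on $\lambda_Z$ is optimal too.
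\end{rem}

\section{On Lang's conjecture}\label{sec:C}

\begin{proof}[Proof of Theorem \ref{thmC}]
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) were proved in \S\ref{sec:A}, and (c)$\Rightarrow$(d) is clear. In positive characteristic, (d)$\Rightarrow$(a) is \cite[Theorem C]{DY25}.

In characteristic zero we may take $\bK=\bC$, and we argue by induction on $\dim X>0$. Properties (a) and (d) are unchanged by finite \'etale covers and proper modifications. So we may assume that $X$ is smooth and that the Zariski closure $H$ of the monodromy group is connected. By induction, every proper closed subvariety through a very general point is of log general type.

If $H$ is not solvable, then by Theorem \ref{thm:CDY} we may assume that $X$ dominates a positive-dimensional variety of log general type. If $H$ is solvable, then $H_1(X,\mathbb Z)$ is infinite, and the quasi-Albanese map is non-constant. In either case we have a dominant morphism $X\to X'$ with $\dim X'>0$ and $\bar\kappa(X')\ge0$.

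Suppose that it is generically finite. In the first case $X$ is clearly of log general type. In the second case $X$ has maximal quasi-Albanese dimension, and then (d)$\Rightarrow$(a) is \cite[Theorem C]{CDY25a}.

Otherwise pass to the Stein factorization. A very general fibre $F$ is positive-dimensional and of log general type. Subadditivity for such fibres \cite{KP17} gives $\bar\kappa(X)\ge\dim F+\bar\kappa(X')>0$. A very general fibre of the logarithmic Iitaka fibration therefore has dimension less than $\dim X$. It has logarithmic Kodaira dimension zero, and it is of log general type by induction. So it is a point, and $X$ is of log general type.
\end{proof}

\begin{thebibliography}{CDHP26}

\bibitem[ACM13]{ACM13} E. Artal Bartolo, J. I. Cogolludo-Agust\'in and D. Matei, \emph{Characteristic varieties of quasi-projective manifolds and orbifolds}, Geom. Topol. \textbf{17} (2013).

\bibitem[BBT23]{BBT23} B. Bakker, Y. Brunebarbe and J. Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. \textbf{232} (2023).

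\bibitem[Bri09]{Bri09} M. Brion, \emph{Anti-affine algebraic groups}, J. Algebra \textbf{321} (2009).

\bibitem[Bri13]{Bri13} M. Brion, \emph{The coherent cohomology ring of an algebraic group}, Algebr. Represent. Theory \textbf{16} (2013).

\bibitem[Bru22]{Bru22} Y. Brunebarbe, \emph{Hyperbolicity in presence of a large local system}, arXiv:2207.03283.

\bibitem[Bui86]{Bui86} A. Buium, \emph{Differential function fields and moduli of algebraic varieties}, Lecture Notes in Math. 1226, Springer, 1986.

\bibitem[Bui92]{Bui92} A. Buium, \emph{Intersections in jet spaces and a conjecture of S. Lang}, Ann. of Math. \textbf{136} (1992).

\bibitem[CCE15]{CCE15} F. Campana, B. Claudon and P. Eyssidieux, \emph{Repr\'esentations lin\'eaires des groupes k\"ahl\'eriens: factorisations et conjecture de Shafarevich lin\'eaire}, Compos. Math. \textbf{151} (2015).

\bibitem[CDHP26]{CDHP26} J. Cao, Y. Deng, C. D. Hacon and M. P\u aun, \emph{Two-step nilpotent monodromy of local systems on special varieties}, arXiv:2603.14539.

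\bibitem[CDY25a]{CDY25a} B. Cadorel, Y. Deng and K. Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties (I): Maximal quasi-Albanese dimension by Nevanlinna theory}, arXiv:2511.04405.

\bibitem[CDY25b]{CDY25b} B. Cadorel, Y. Deng and K. Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties (II): via non-abelian Hodge theories}, arXiv:2512.15367.

\bibitem[CDY25c]{CDY25c} B. Cadorel, Y. Deng and K. Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties (III): applications}, arXiv:2512.20360.

\bibitem[DD19]{DD19} G. Di Cerbo and L. F. Di Cerbo, \emph{On Seshadri constants of varieties with large fundamental group}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{19} (2019).

\bibitem[DY25]{DY25} Y. Deng and K. Yamanoi, \emph{Linear Shafarevich conjecture in positive characteristic, hyperbolicity and applications}, J. Reine Angew. Math. (2025), arXiv:2403.16199.

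\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[GS69]{GS69} P. Griffiths and W. Schmid, \emph{Locally homogeneous complex manifolds}, Acta Math. \textbf{123} (1969).

\bibitem[Kol73]{Kol73} E. R. Kolchin, \emph{Differential algebra and algebraic groups}, Academic Press, 1973.

\bibitem[KP17]{KP17} S. Kov\'acs and Z. Patakfalvi, \emph{Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem[Lan86]{Lan86} S. Lang, \emph{Hyperbolic and Diophantine analysis}, Bull. Amer. Math. Soc. \textbf{14} (1986).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[NWY08]{NWY08} J. Noguchi, J. Winkelmann and K. Yamanoi, \emph{The second main theorem for holomorphic curves into semi-abelian varieties II}, Forum Math. \textbf{20} (2008).

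\bibitem[PS03]{PS03} M. van der Put and M. F. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem[PZ03]{PZ03} A. Pillay and M. Ziegler, \emph{Jet spaces of varieties over differential and difference fields}, Selecta Math. \textbf{9} (2003).

\bibitem[Sch73]{Sch73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973).

\bibitem[Sta65]{Sta65} J. Stallings, \emph{Homology and central series of groups}, J. Algebra \textbf{2} (1965).

\bibitem[Yam04]{Yam04} K. Yamanoi, \emph{Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties}, Forum Math. \textbf{16} (2004).

\bibitem[Yam10]{Yam10} K. Yamanoi, \emph{On fundamental groups of algebraic varieties and value distribution theory}, Ann. Inst. Fourier \textbf{60} (2010).

\bibitem[Yam19]{Yam19} K. Yamanoi, \emph{Pseudo Kobayashi hyperbolicity of subvarieties of general type on abelian varieties}, Tohoku Math. J. \textbf{71} (2019).

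\bibitem[Yam23]{Yam23} K. Yamanoi, \emph{Bloch's principle for holomorphic maps into subvarieties of semi-abelian varieties}, arXiv:2304.05715.

\end{thebibliography}

\end{document}
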